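\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.4in]{geometry}
\usepackage[colorlinks]{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\CAlg}{\operatorname{CAlg}}
\newcommand{\Map}{\operatorname{Map}}
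\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\ol}{\overline}
\newcommand{\tqed}{\leavevmode\unskip\penalty9999\hbox{}\nobreak\hfill\quad\hbox{$\triangleleft$}}

\begin{document}

\title{Orienting Lubin--Tate spectra by attaching cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Balderrama's theorem that $H_\infty$ periodic complex
orientations of Lubin--Tate spectra of height $h\leq 2$ refine to $\bbE_\infty$
orientations. The proof attaches cells to an algebra with polynomial homotopy
until only the Lubin--Tate spectrum is left. It needs neither an obstruction
theory nor Koszul resolutions, and it shows that the refinement exists and is
unique at every height.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be the Lubin--Tate spectrum of a formal group $\bbG_0$ of finite height
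$h$ over a perfect field $\kappa$ of characteristic $p$, and let $MUP$ be the
$\bbE_\infty$ Thom spectrum over $\bbZ\times BU$. A homotopy ring map
$MUP\to E$ can come from an $\bbE_\infty$ map only if it respects power
operations, that is, only if it is $H_\infty$. Balderrama
\cite[Theorem 6.5.3]{Bal} proved the converse for $h\leq 2$. He places the
obstructions in the Quillen cohomology of a ring with power operations, and
deduces from Rezk's Koszulity theorem \cite{RezK} that this cohomology vanishes
above degree $h$. For $h\leq2$, the remaining obstructions to existence vanish
by parity.

In this paper we build the required map directly, by repeating two pushouts.
The height plays no part in the construction, and uniqueness comes out of the
same argument.

\begin{theorem*}[Theorem \ref{thm:orientations}]
Let $E$ be a Lubin--Tate spectrum of any height. Each $H_\infty$ orientation
$MUP\to E$ underlies an $\bbE_\infty$ orientation, which is unique up to
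homotopy.
\tqed
\end{theorem*}

Balderrama's theorem also has clauses about arbitrary $K(1)$-local
even-periodic $\bbE_\infty$ rings and about $KU$. We prove these as well.

\subsection{Preliminaries}

The theorem above rests on three quoted results: Borel's theorem on Hopf
algebras (Theorem \ref{thm:borel}), the theorem of Kashiwabara and Strickland
that free $K(h)$-local $E$-algebras are polynomial (Theorem \ref{thm:free}),
and the description of power operations by isogenies (Theorem
\ref{thm:isogenies}). The last two are also the starting point of the proof in
\cite{Bal}. No result of \cite{Bal} or \cite{RezK} is used.

\subsection{Algebra}

Section \ref{sec:hopf} contains the one piece of general algebra that we need.
It says that a comodule algebra over a suitable polynomial Hopf algebra is
itself polynomial as soon as its only coinvariants are the scalars. This is a
graded counterpart of Rosenlicht's theorem that homogeneous spaces of split
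unipotent groups are affine spaces \cite{Ros}.

\subsection{Applications}

Section \ref{sec:lt} concerns $K(h)$-local $\bbE_\infty$ algebras over $E$
whose homotopy is either polynomial on even classes or exterior on odd classes.
The argument has three steps.
\begin{enumerate}
\item If the generators of a polynomial algebra are set equal to scalars,
compatibly with power operations, then the result is exterior. Such scalars can
always be found.
\item If the generators of an exterior algebra are set equal to zero, then the
result is polynomial. This is where Section \ref{sec:hopf} is used.
\item Alternating (1) and (2) gives a sequence of nonzero algebras in which
every exterior generator dies at the next stage. Its colimit is $E$.
\end{enumerate}
The map from the first algebra to the colimit is the map we want. Section
\ref{sec:orientations} applies this to orientations and compares the result
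with earlier work.

The idea of reaching a Lubin--Tate spectrum by attaching cells is due to
Burklund, Schlank, and Yuan \cite{BSY}. Their construction applies to all
nonzero algebras and may enlarge the residue field. What we add is step (2),
which keeps control of the homotopy ring at each stage and so keeps $\kappa$
fixed. The passage from polynomial to exterior to even algebras is familiar
from the bar spectral sequence, as in \cite[Section 5]{Str}.

\section{Hopf algebras}\label{sec:hopf}

In this section all algebras are commutative algebras over the perfect field
$\kappa$, and gradings carry no signs.

\subsection{Review}

A nonnegatively graded Hopf algebra $H$ is \textit{connected} if $H_0=\kappa$,
and \textit{of finite type} if each $H_n$ is finite-dimensional.

\begin{theorem}[{Borel; \cite[Theorem 7.11]{MM}}]\label{thm:borel}
A connected graded Hopf algebra of finite type is, as an algebra, a tensor
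product of polynomial and truncated polynomial algebras on single homogeneous
generators. In particular, if it is reduced then it is polynomial.
\qed
\end{theorem}

\subsection{Comodule algebras}

A \textit{comodule algebra} over $H$ is an algebra $D$, not assumed graded,
with a counital and coassociative algebra map $\rho\colon D\to D\otimes H$. An
element $d$ is \textit{coinvariant} if $\rho(d)=d\otimes1$.

\begin{prop}\label{prop:comodule}
Let $H$ be a reduced, cocommutative, connected graded Hopf algebra of finite
type. Let $D$ be a nonzero comodule algebra whose only coinvariants are the
scalars. Then $D$ is a polynomial algebra on countably many generators.
\end{prop}
\begin{proof}
Write $\rho_n\colon D\to D\otimes H_n$ and
$\Delta_{i,j}\colon H_{i+j}\to H_i\otimes H_j$ for the components of the
coaction and the coproduct, so that
\[
(\rho_i\otimes 1)\rho_j=(1\otimes\Delta_{i,j})\rho_{i+j}.\tag{$*$}
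\]
The subspaces $D_n=\{d:\rho_m(d)=0\text{ for all }m>n\}$ form an exhaustive
multiplicative filtration with $D_0=\kappa$. For $d\in D_n$, the cases $i+j>n$
of $(*)$ show that $\rho_j(d)\in D_{n-j}\otimes H_j$. In particular
$\rho_n(d)\in H_n$, and the maps $\rho_n\colon D_n/D_{n-1}\to H_n$ identify
$\operatorname{gr}D$ with a graded subalgebra $H'\subset H$.

The cases $i+j=n$ of $(*)$ show that $\Delta(H')\subset H'\otimes H$. By
cocommutativity, $\Delta(H')\subset H'\otimes H'$. So $H'$ is a reduced
connected Hopf algebra of finite type, and is polynomial by Theorem
\ref{thm:borel}. Lifts of its homogeneous generators freely generate $D$.
\end{proof}

\section{Lubin--Tate spectra}\label{sec:lt}

In this section, \textit{module} means $K(h)$-local $E$-module and
\textit{algebra} means $K(h)$-local $\bbE_\infty$ algebra over $E$. Sums,
tensor products, and colimits are $K(h)$-localized. We write $\bbP$ for the
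free algebra functor, $\CAlg_E(A,B)$ for the space of algebra maps, and
$A_0=\pi_0A$. Countable families may be finite or empty.

\subsection{Completions}\label{ssec:completions}

Let $\frakm=(u_0,\ldots,u_{h-1})$ be the maximal ideal of $E_0$. For a module
$M$, set
\[
\ol M=\pi_*\bigl(M/(u_0,\ldots,u_{h-1})\bigr),
\]
regarded as $\bbZ/2$-graded by means of a unit in $\pi_2E$. On $E$-modules,
$K(h)$-localization is completion at $\frakm$. Hence
$M\mapsto M/(u_0,\ldots,u_{h-1})$ detects equivalences and takes localized
colimits to colimits of spectra.

Call a family of homogeneous elements $x\in\pi_*M$ a \textit{basis} if the map
$\bigoplus_x\Sigma^{|x|}E\to M$ is an equivalence. In this case $\pi_*M$ is the
$\frakm$-adic completion of a free module, so it is torsion-free and
$\ol M=\pi_*M/\frakm$. Moreover, any lift of a homogeneous basis of $\ol M$ is
again a basis, and $\ol{M\otimes N}=\ol M\otimes_\kappa\ol N$ if $N$ also has a
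basis. The following is standard; compare \cite[Proposition 8.4]{HS}.

\begin{lemma}\label{lem:even}
If $\ol M$ is even, then $M$ has a basis in degree $0$.
\end{lemma}
\begin{proof}
Let $N$ be a module and $u\in\frakm$, and suppose $\pi_*(N/u)$ is even. Then
the groups $\pi_*(N/u^k)$ are even and form a tower of surjections. As
$N=\lim_kN/u^k$, it follows that $\pi_*N$ is even and
$\pi_0(N/u)=\pi_0(N)/u$. Applying this to $u_{h-1},\ldots,u_0$ in turn gives
$\ol M=\pi_0M/\frakm$. Now lift a basis of this vector space.
\end{proof}

\begin{defn}\label{def:polynomial}
An algebra is \textit{polynomial} on a countable family of elements of $\pi_0$
if the monomials in them form a basis. It is \textit{exterior} on a countable
family of elements of $\pi_1$ if the square-free monomials in them form a
basis.
\tqed
\end{defn}

By Lemma \ref{lem:even}, $A$ is polynomial if and only if $\ol A$ is even and
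$A_0/\frakm$ is a polynomial ring over $\kappa$ on countably many generators.
If $B$ is exterior, then $\ol B$ is an exterior algebra, even for $p=2$, since
odd classes square to zero in the torsion-free ring $\pi_*B$.

\subsection{Power operations}

The decomposition $\bbP E=\bigoplus_nE\otimes B\Sigma_{n+}$ grades
$\ol{\bbP E}$ by \textit{weight}, and the diagonal $E\to E\oplus E$ gives it a
cocommutative coproduct.

\begin{theorem}[{Kashiwabara, Strickland; \cite[Theorem 3.2, Proposition
5.1]{Str}}]\label{thm:free}
$\ol{\bbP E}$ is even. Graded by weight, it is a connected Hopf algebra of
finite type, and it is polynomial on homogeneous generators.
\qed
\end{theorem}

The reference treats the Honda formal group. Every $\bbG_0$ becomes isomorphic
to this one over an algebraic closure, so in general $\ol{\bbP E}$ is even,
reduced, and of finite type, and Theorem \ref{thm:borel} applies.

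An element $a\in A_0$ determines an algebra map $\bbP E\to A$, and we write
$\alpha(a)$ for the image of $\alpha\in\pi_0\bbP E$. These are the \textit{power
operations}. By Theorem \ref{thm:free}, the free algebra on countably many
classes $v_i$ of degree $0$ is polynomial on classes $\alpha(v_i)$ of positive
weight. We may take the $v_i$ to be among these generators, as they span weight
$1$.

\begin{defn}
A \textit{$\bbT$-augmentation} of an algebra $A$ is a map of $E_0$-algebras
$\phi\colon A_0\to E_0$ that commutes with all power operations.
\tqed
\end{defn}

To produce these we use isogenies. For a complete Noetherian local ring
$(S,\frakn)$, let $\Def(S)$ be the category of deformations of $\bbG_0$ to $S$
and isogenies deforming a power of Frobenius. An object $\bbH$ is classified by
a local map $c_\bbH\colon E_0\to S$. A morphism $f$ of degree $p^r$ is
classified by a local map $c_f\colon\calO_r\to S$. Here $\calO_r$ is a finite
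free local $E_0$-algebra with residue field $\kappa$, whose unit map classifies
the source of $f$.

\begin{theorem}[{\cite[Theorems A and B, Sections 11--12]{RezC}; summarized in
\cite[Sections 1 and 3]{RezF}}]\label{thm:isogenies}
There are ring maps $P_r\colon A_0\to\calO_r\otimes_{E_0}A_0$, natural in the
algebra $A$, with the following properties.
\begin{enumerate}
\item Let $X(\bbH)$ be the set of ring maps $\xi\colon A_0\to S$ extending
$c_\bbH$. The formula $f_*\xi=(c_f\otimes\xi)P_r$ makes $X$ a functor on
$\Def(S)$.
\item $P_r(a)\equiv 1\otimes a^{p^r}$ modulo the maximal ideal of $\calO_r$.
\item If $A_0$ is torsion-free, then a map of $E_0$-algebras
$\phi\colon A_0\to E_0$ is a $\bbT$-augmentation if and only if
$f_*(c_\bbH\phi)=c_{\bbH'}\phi$ for all $S$ and all $f\colon\bbH\to\bbH'$ in
$\Def(S)$.
\qed
\end{enumerate}
\end{theorem}

The next lemma is a case of the cofreeness theorem of Rezk \cite{RezF} and
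Burklund--Schlank--Yuan \cite[Theorem 3.4]{BSY}. We include Rezk's argument,
which follows Ando \cite{And} and Zhu \cite{Zhu}.

\begin{lemma}\label{lem:cofree}
If $A$ is polynomial, then each map of $\kappa$-algebras $\ol A\to\kappa$ lifts
to a unique $\bbT$-augmentation. In particular, $A$ has a $\bbT$-augmentation.
\end{lemma}
\begin{proof}
On $\bbG_0$, multiplication by $p$ is the $h$-fold Frobenius followed by an
isomorphism. So it defines a natural morphism $[p]\colon\bbH\to\bbH^+$ in
$\Def(S)$, where $\bbH^+$ is the same formal group with its deformation
structure twisted by an automorphism of the pair $(\kappa,\bbG_0)$. The functor
$\bbH\mapsto\bbH^+$ is an equivalence. Taking $[p]$ on the universal
deformation, set $\Psi=(c_{[p]}\otimes1)P_h$. This is a natural ring
endomorphism of $A_0$ with
\[
[p]_*\xi=\xi\Psi,\qquad \Psi(a)\equiv a^{p^h}\pmod{\frakm A_0}.
\]
On $E_0$ it represents $\bbH\mapsto\bbH^+$, and so is an automorphism. Writing
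$\Psi(a)=a^{p^h}+\sum u_ib_i$, we see that for $\xi,\eta\in X(\bbH)$ and
$k\geq1$,
\[
\xi\equiv\eta\pmod{\frakn^k}\quad\Longrightarrow\quad
[p]_*\xi\equiv[p]_*\eta\pmod{\frakn^{k+1}}.\tag{$**$}
\]

The maps of $E_0$-algebras $A_0\to E_0$ lifting the given map form a complete
metric space under uniform $\frakm$-adic distance, which is nonempty because
$A$ is polynomial. By $(**)$, the self-map $\xi\mapsto\Psi^{-1}\xi\Psi$ of this
space is a contraction. Let $\phi$ be its unique fixed point. Since
$\bbT$-augmentations commute with $\Psi$, it remains to show that $\phi$ is
one.

Put $\phi_\bbH=c_\bbH\phi$, so that $[p]_*\phi_\bbH=\phi_{\bbH^+}$. We show by
induction on $k$ that $f_*\phi_\bbH\equiv\phi_{\bbH'}$ modulo $\frakn^k$ for
every $f\colon\bbH\to\bbH'$. For $k=1$, both sides are congruent to
$a\mapsto\phi_\bbH(a)^{\deg f}$, by Theorem \ref{thm:isogenies}(2) for $A$ and
for $E$. Given the claim for $k$, $(**)$ yields
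\[
f^+_*\phi_{\bbH^+}=[p]_*f_*\phi_\bbH\equiv[p]_*\phi_{\bbH'}=\phi_{(\bbH')^+}
\pmod{\frakn^{k+1}}.
\]
Every morphism is isomorphic to one of the form $f^+$, so this completes the
induction. Now apply Theorem \ref{thm:isogenies}(3).
\end{proof}

\subsection{Attaching cells}

We first pass from polynomial algebras to exterior algebras.

\begin{lemma}\label{lem:pushout}
Let $f\colon F\to A$ and $g\colon F\to E$ be algebra maps such that $\pi_0g$
factors through $\pi_0f$. Suppose that $F$ is polynomial on elements $x_i$ and
$y_j$, and that $A$ is polynomial on the $f(x_i)$. Then $A\otimes_FE$ is
exterior.
\end{lemma}
\begin{proof}
The summand of $F$ spanned by the monomials in the $x_i$ maps by an equivalence
to $A$. Subtracting elements of this summand from the $y_j$ gives another set
of polynomial generators, as one sees in $\ol F$. So we may assume that
$f(y_j)=0$, and then also $g(y_j)=0$.

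Nullhomotopies of the $f(y_j)$ extend $f$ to maps of $F$-modules $F/y_j\to A$.
Their product
\[
\operatorname*{colim}_n\,F/y_1\otimes_F\cdots\otimes_FF/y_n\to A
\]
is an equivalence, because the $y_j$ form a regular sequence in $\ol F$ with
quotient $\ol A$. Now extend scalars along $g$. Each $F/y_j$ becomes
$E\oplus\Sigma E$, which maps to $A\otimes_FE$ by $1$ and a class $z_j$ of
degree $1$. The equivalence then says that the square-free monomials in the
$z_j$ form a basis.
\end{proof}

\begin{ex}\label{ex:odd}
Let $V$ be a countable sum of copies of $\Sigma E$. Then
$\bbP V=E\otimes_{\bbP\Sigma^{-1}V}E$ is exterior by Lemma \ref{lem:pushout}.
In that proof, $z_j$ is the difference of the two nullhomotopies of $y_j$ in
the pushout. When $y_j$ is a basis element of $\Sigma^{-1}V$, this is the
corresponding basis element of $V$, up to sign. So the exterior generators of
$\bbP V$ may be taken to include the basis of $V$.
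\tqed
\end{ex}

\begin{prop}\label{prop:toexterior}
Let $A$ be polynomial on elements $a_i$, and let $\phi$ be a
$\bbT$-augmentation. Then there is a map from $A$ to an exterior algebra
sending each $a_i$ to the scalar $\phi(a_i)$.
\end{prop}
\begin{proof}
Let $F$ be free on classes $v_i$ of degree $0$, and define $f\colon F\to A$ and
$g\colon F\to E$ by $f(v_i)=a_i$ and $g(v_i)=\phi(a_i)$. Since $\phi$ commutes
with power operations, $\pi_0g$ and $\phi\circ\pi_0f$ agree on the polynomial
generators $\alpha(v_i)$, and so are equal. By Lemma \ref{lem:pushout}, the map
$A\to A\otimes_FE$ is as required.
\end{proof}

The return trip is the main point of the paper.

\begin{prop}\label{prop:topolynomial}
Every exterior algebra maps to a polynomial algebra.
\end{prop}
\begin{proof}
Let $B$ be exterior on $z_1,z_2,\ldots$, and let
$V=\bigoplus_j\Sigma E\to B$ classify these elements. We show that the algebra
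\[
C=B\otimes_{\bbP V}E
\]
obtained by killing them is polynomial.

We use two bar spectral sequences. Recall that if $\Lambda$ is an exterior
algebra on odd classes, then $\Tor_s^\Lambda(\kappa,\kappa)$ has internal
degree congruent to $s$ modulo $2$, and so has even total degree. By Example
\ref{ex:odd}, $\ol{\bbP V}=\Lambda(z_j,w_k)$ for some further odd classes
$w_k$. After subtracting from each $w_k$ an odd polynomial in the $z_j$, we may
assume that it maps to zero in $\ol B$. The spectral sequence
\[
\Tor^{\ol{\bbP V}}(\ol B,\kappa)=\Tor^{\Lambda(w_k)}(\kappa,\kappa)
\Longrightarrow\ol C
\]
is therefore even and collapses. So $\ol C$ is even and nonzero, and $C$ has a
basis by Lemma \ref{lem:even}. The $z_j$ act by zero on $\ol C$, so the
spectral sequence
\[
\Tor^{\ol B}(\ol C,\ol C)=\ol C\otimes\ol C\otimes\Tor^{\ol B}(\kappa,\kappa)
\Longrightarrow\ol{C\otimes_BC}
\]
is also even and collapses. In particular, its edge map
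$e\colon\ol C\otimes\ol C\to\ol{C\otimes_BC}$ is injective.

For any algebra $T$, the space $\CAlg_E(C,T)$ is the fiber over $0$ of the map
from $\CAlg_E(B,T)$ to the space of module maps $\Map_E(V,T)$. Thus
$\CAlg_E(C,T)\to\CAlg_E(B,T)$ is a principal fibration for the group
$\Omega\Map_E(V,T)=\CAlg_E(\bbP\Sigma V,T)$, naturally in $T$. By the Yoneda
lemma, the action and its shear map give a coaction and an equivalence
\[
\rho\colon C\to C\otimes\bbP\Sigma V,\qquad
C\otimes_BC\simeq C\otimes\bbP\Sigma V
\]
in the homotopy category of algebras. So $\ol C$ is a comodule algebra over
$H=\ol{\bbP\Sigma V}$, and $e$ is identified with
$c\otimes c'\mapsto(c\otimes1)\rho(c')$. If $c$ is coinvariant, then
injectivity of $e$ gives $c\otimes1=1\otimes c$, so $c$ is a scalar.

Finally, the coproduct of $H$ is induced by the diagonal of $\Sigma V$, and
$\Sigma V\simeq\bigoplus_jE$ by periodicity. So $H$ is a countable tensor
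product of copies of the Hopf algebra $\ol{\bbP E}$. Grade the $j$th copy by
$j$ times the weight. By Theorem \ref{thm:free}, $H$ is then reduced,
cocommutative, connected, and of finite type. Proposition \ref{prop:comodule}
shows that $\ol C$ is polynomial, and hence so is $C$.
\end{proof}

\subsection{Mapping spaces}

We now alternate the two constructions.

\begin{prop}\label{prop:point}
Every exterior algebra maps to $E$.
\end{prop}
\begin{proof}
Starting from an exterior algebra $B^0$, Proposition \ref{prop:topolynomial},
Lemma \ref{lem:cofree}, and Proposition \ref{prop:toexterior} give a sequence
\[
B^0\to A^1\to B^1\to A^2\to B^2\to\cdots
\]
with each $A^n$ polynomial and each $B^n$ exterior. Let $B^\infty$ be the
colimit. The ring map $\ol{B^n}\to\ol{B^{n+1}}$ factors through an even ring,
so it kills the exterior generators and has image $\kappa$. Thus
$\ol{B^\infty}=\kappa$, and the unit $E\to B^\infty$ is an equivalence.
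\end{proof}

\begin{theorem}\label{thm:maps}
Let $A$ be polynomial. Then each $\bbT$-augmentation of $A$ is induced by an
algebra map $A\to E$, which is unique up to homotopy.
\end{theorem}
\begin{proof}
Given $\phi$, Propositions \ref{prop:toexterior} and \ref{prop:point} provide
a composite $A\to B\to E$ that agrees with $\phi$ on polynomial generators, and
so on all of $A_0$. If $f,g\colon A\to E$ both induce $\phi$, then their
pushout $E\otimes_AE$ is exterior by Lemma \ref{lem:pushout}, and so maps to
$E$. Such a map is precisely a homotopy between the algebra maps $f$ and $g$.
\end{proof}

\section{Orientations}\label{sec:orientations}

\subsection{General bases at height one}

This subsection is needed only for the clause of Balderrama's theorem in which
the target is an arbitrary $K(1)$-local even-periodic ring. Here a single
pushout is enough. The method, presenting an algebra by means of $\theta$, is
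that of Hopkins \cite{Hop}.

Let $R$ be a $K(1)$-local $\bbE_\infty$ ring with even homotopy. We work with
$K(1)$-local, equivalently $p$-complete, modules and algebras over $R$, and
define bases and polynomial algebras as before. Suppose that $M$ has a basis in
degree $0$. Then $\pi_0M$ is the Ext-$p$-completion of a free $R_0$-module. So
$\pi_0M/p^k$ is free over $R_0/p^k$ on the basis, and an $R_0$-linear map
$\pi_0M\to R_0$ is determined by its values on the basis. Any lift of a basis
of $\pi_0M/p$ is again a basis of $M$. Indeed, lifting the change of basis and
its inverse gives module maps whose two composites have the form $1+pw$, and
these are equivalences by $p$-completeness.

\begin{theorem}[{McClure; \cite[Chapter IX]{BMMS}, \cite{Hop}}]
\label{thm:mcclure}
There is a power operation $\theta$ making $\pi_0$ of each $K(1)$-local
$\bbE_\infty$ ring into a $\theta$-ring, also called a $\delta$-ring. The free
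$R$-algebra on a class $v$ of degree $0$ is polynomial on
$v,\theta v,\theta^2v,\ldots$.
\qed
\end{theorem}

Recall that in a $\theta$-ring, $\theta(x+y)-\theta x-\theta y$ is an integer
polynomial in $x$ and $y$, and $\theta(xy)$ is an integer polynomial in
$x,y,\theta x,\theta y$. Also, $\theta$ is $p$-adically continuous.

\begin{prop}\label{prop:heightone}
Let $A$ be a polynomial $R$-algebra. Then each map of $\theta$-rings
$\phi\colon A_0\to R_0$ under $R_0$ is induced by an $R$-algebra map $A\to R$,
which is unique up to homotopy.
\end{prop}
\begin{proof}
Let $F$ be free on classes $v_i$, and let $f\colon F\to A$ send these to
polynomial generators $a_i$. Let $F^{(n)}\subset F_0$ be the $p$-adic closure
of the $R_0$-algebra generated by the $\theta^jv_i$ with $j\leq n$, so that
$\theta F^{(n)}\subset F^{(n+1)}$. The summand spanned by the monomials in the
$v_i$ maps by an equivalence to $A$, so there are $c_i\in F^{(0)}$ with
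$f(c_i)=\theta a_i$. Set $w_i=\theta v_i-c_i$. Then $f(w_i)=0$, and by
induction on $n$,
\[
\theta^nw_i\in\theta^{n+1}v_i+F^{(n)}.
\]
Modulo $p$ this is a triangular change of variables, so $F$ is polynomial on
the $v_i$ and the $\theta^nw_i$. Thus the monomials in the $v_i$ form a basis
of $F$ over the free algebra $F'$ on the $w_i$, and $f$ induces an equivalence
$F\otimes_{F'}R\simeq A$. We obtain a fiber sequence
\[
\CAlg_R(A,R)\to\CAlg_R(F,R)\to\CAlg_R(F',R).
\]
The last two spaces are products of copies of $\Omega^\infty R$, and
$\pi_1R=0$. So $\pi_0\CAlg_R(A,R)$ is the set of families $r_i\in R_0$ for
which the map $g\colon F\to R$ with $g(v_i)=r_i$ kills the $w_i$. The family
$r_i=\phi(a_i)$ qualifies: in this case $\pi_0g=\phi\circ\pi_0f$, since the two
agree on the generators $\theta^jv_i$.
\end{proof}

\subsection{Highly structured orientations}

For an even-periodic ring spectrum $T$, homotopy ring maps $MUP\to T$
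correspond to coordinates on its formal group. As in \cite{Bal}, when $T$ is
$\bbE_\infty$ we call a coordinate \textit{norm-coherent} if this map is
$H_\infty$. For Lubin--Tate spectra, these coordinates are understood through
work of Ando \cite{And}, Ando--Hopkins--Strickland \cite{AHS}, Zhu \cite{Zhu},
and Rezk \cite{RezF}.

The earlier results on $\bbE_\infty$ refinements are as follows. Hahn and Yuan
\cite{HY} constructed $\bbE_\infty$ maps $MUP\to E$ for $h=1$ and
$\kappa=\bbF_2$. Balderrama proved parts (1) and (2) below, and the existence
statement of (3) for $h\leq2$. Senger \cite{Sen} added uniqueness at $h=2$,
using the calculation of the strict units of $E$. He also treated
$MU$-orientations of all even Landweber exact $\bbE_\infty$ rings of height at
most $2$, by combining the obstruction theory of Hopkins and Lawson \cite{HL}
with the Morava $K$-theory of certain extraspecial and related $p$-groups. At
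arbitrary heights, the chromatic Nullstellensatz gives the existence of an
$\bbE_\infty$ orientation when $\kappa$ is algebraically closed \cite{BSY}, and
Quinn and Zhu \cite{QZ} construct $\bbE_6$ orientations for every $\kappa$. To
our knowledge, (3) is new for $h\geq3$ in the generality stated.

\begin{theorem}\label{thm:orientations}
Each of the following coordinates is induced by an $\bbE_\infty$ map out of
$MUP$, which is unique up to homotopy:
\begin{enumerate}
\item Any norm-coherent coordinate for a $K(1)$-local even-periodic
$\bbE_\infty$ ring $R$;
\item The coordinate $1-L$ for $KU$, with formal group law $x+y-xy$, where $L$
is the tautological line bundle;
\item Any norm-coherent coordinate for a Lubin--Tate spectrum $E$ of any
height.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Y=\bigoplus_{n\geq0}MU(n)$ be the $\bbE_\infty$ Thom spectrum over
$\coprod_nBU(n)$. Then $MUP=Y[\beta^{-1}]$, where $\beta\in\pi_2Y$ is the
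bottom cell of $MU(1)$. So $\CAlg(MUP,T)$ is the union of the components of
$\CAlg(Y,T)$ on which $\beta$ becomes a unit. A coordinate sends $\beta$ to a
unit, so we may work with $Y$ throughout. If $T$ is even with a unit in degree
$2$, then the Thom isomorphism gives
\[
T_*Y=\operatorname{Sym}_{T_*}T_*MU(1)=T_*[b_0,b_1,\ldots],\qquad |b_i|=0.
\]

(1, 3)~~Let $T$ be $R$ or $E$, and let $A$ be the $K(1)$- or
$K(h)$-localization of $T\otimes Y$, respectively. Then $A$ is polynomial and
$\CAlg(Y,T)=\CAlg_T(A,T)$. A homotopy ring map $Y\to T$ has a $T$-linear
extension $A\to T$, and is determined by the resulting map
$\phi\colon A_0\to T_0$. If the original map is $H_\infty$, then so is the
extension, and so $\phi$ commutes with power operations. Now apply Proposition
\ref{prop:heightone} or Theorem \ref{thm:maps}.

(2)~~As in \cite{Bal}, we use the arithmetic square. By Ando's criterion
\cite{And}, \cite[Proposition 6.1]{AHS}, a coordinate for a Lubin--Tate
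spectrum is norm-coherent if its norm along each isogeny deforming a power of
Frobenius is the coordinate of the target. For $KU_p$ these isogenies are
$L\mapsto L^q$ with $q$ a power of $p$, and the criterion for $1-L$ is the
identity
\[
\prod_{\zeta^q=1}(1-\zeta L)=1-L^q.
\]
So $1-L$ is induced by a unique element of $\pi_0\CAlg(Y,KU_p)$ for each $p$.

Rationally, $Y$ is the free $\bbE_\infty$ ring on $MU(1)$. Hence for $T$ even
and rational, $\CAlg(Y,T)$ has simply connected components, indexed by
$T^0MU(1)$. It follows that $\pi_0\CAlg(Y,KU)$ is the pullback of the diagram
of sets
\[
KU_\bbQ^0MU(1)\longrightarrow
\Bigl(\prod_pKU_p\Bigr)_\bbQ^0MU(1)\longleftarrow
\prod_p\pi_0\CAlg(Y,KU_p).
\]
The coordinate $1-L$ determines exactly one element of this pullback. This
element induces $1-L$ integrally, because $KU^0MU(1)$ injects into
$KU^0_\bbQ MU(1)$.
\end{proof}

\begin{rmk}
Together with Lemma \ref{lem:cofree}, the proof identifies
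$\pi_0\CAlg(MUP,E)$ with the set of coordinates on $\bbG_0$. Since
$L_{K(h)}(E\otimes MU)$ is also polynomial, Theorem \ref{thm:maps} likewise
shows that each $H_\infty$ map $MU\to E$ has a unique $\bbE_\infty$ refinement.
We have not addressed the higher homotopy groups of these mapping spaces, for
which see \cite[Theorem 6.5.1]{Bal}.
\tqed
\end{rmk}

\end{document}
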